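\documentclass{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mcg}{\mathrm{Mod}_g}
\newcommand{\mf}{\mathcal{MF}_g}
\newcommand{\pmf}{\mathcal{PMF}_g}
\newcommand{\cur}{\mathcal{C}_g}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbf{R})}

\begin{document}

\title[Effective curve counting via the horocycle flow]{Effective curve counting via the horocycle flow:\\ A short proof for every topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Arana-Herrera proved that, on a closed orientable surface of genus $g\geq 2$, the number of filling closed curves of a given topological type having intersection number at most $L$ with a filling geodesic current is a constant times $L^{6g-6}$, up to a power saving error. We give a short proof. Its only deep input is the spectral gap of the $\SL$ action on the moduli space of quadratic differentials. It uses neither lattice point counts in Teichm\"uller space nor the tracking principle, and it applies to closed curves of every topological type, filling or not.
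\end{abstract}

\maketitle

\thispagestyle{empty}

\tableofcontents

\section{Introduction}

By a theorem of Huber \cite{Hub59}, a closed hyperbolic surface $X$ of genus $g \geq 2$ has asymptotically $e^L/L$ oriented primitive closed geodesics of length at most $L$. The growth becomes polynomial if one keeps only the geodesics of one topological type, that is, those in the mapping class group orbit of one closed curve $\beta$. Mirzakhani showed that their number satisfies
\begin{equation}
\label{eq:asymp}
c(X,\beta,L) \sim n(X,\beta) \cdot L^{6g-6},
\end{equation}
first for simple curves \cite{Mir08} and later for non-simple ones \cite{Mir16}. Erlandsson and Souto \cite{ES16,ES22} found another proof, which covers all types and many other notions of length. These arguments rest on ergodicity and give no rate of convergence.

A power saving error term in (\ref{eq:asymp}) was obtained for simple curves by Eskin, Mirzakhani, and Mohammadi \cite{EMM22}. Wright \cite[Problem 18.2]{Wri20} asked for one in the non-simple case, and Arana-Herrera \cite{AH3} provided it for filling curves. His proof, the only one we know of, occupies three papers. The first \cite{AH1} counts orbit points in bisectors of Teichm\"uller space. The second \cite{AH2} proves a tracking principle, which computes $i(\alpha,\phi\beta)$ for most mapping classes $\phi$ from the action of $\phi$ on Teichm\"uller space. The third \cite{AH3} combines the two.

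Here we give a direct proof. Like the earlier effective results, it depends on the spectral gap established by Avila and Resende \cite{AR12}, following Avila, Gou\"ezel, and Yoccoz \cite{AGY06}. Everything else it takes from the literature is classical and is listed in \S 2. None of the counting theorems just mentioned is used.

\subsection*{Statement of the main theorem.} Let $S_g$ be a closed, connected, oriented surface of genus $g \geq 2$, with mapping class group $\mcg$, space of geodesic currents $\cur$, and intersection pairing $i(\cdot,\cdot)$. A current $\alpha$ is \emph{filling} if $i(\alpha,\delta) > 0$ for all non-zero $\delta \in \cur$. Closed curves are homotopically non-trivial and are taken up to free homotopy. We regard them as unoriented; orienting them multiplies the count of an orbit by a constant, either $1$ or $2$. For a filling current $\alpha$ and a closed curve $\beta$ set
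\[
c(\alpha,\beta,L) := \#\{\gamma \in \mcg \cdot \beta \ | \ i(\alpha,\gamma) \leq L\}.
\]
When $\alpha$ is the Liouville current of a negatively curved metric, this counts closed geodesics by length.

\begin{theorem}
\label{theo:main}
There is a constant $\kappa = \kappa(g) > 0$ with the following property. For each filling current $\alpha \in \cur$ and each closed curve $\beta$ on $S_g$ there is $n(\alpha,\beta) > 0$ such that, for all $L > 0$,
\[
c(\alpha,\beta,L) = n(\alpha,\beta) \cdot L^{6g-6} + O_{\alpha,\beta}\left(L^{6g-6-\kappa}\right).
\]
\end{theorem}

For filling $\beta$ this is \cite[Theorem 1.1]{AH3}. Theorem \ref{theo:strong} below adds uniformity in $\alpha$, a product formula for the leading term, and an explicit value of $\kappa$ in terms of the spectral gap.

\subsection*{The method.} There are two steps. The first is combinatorial. Smoothing the crossings of a curve $\gamma \in \mcg \cdot \beta$ produces a simple multi-curve $\widehat\gamma$, which is an integer point of the space $\mf$ of measured foliations. This can be done in a bounded-to-one way, changing the intersection number with any given current by a bounded amount. The points $\widehat\gamma/L$ then define a measure $m_L$ on $\mf$ which is almost invariant under $\mcg$ and which, at scales above $1/L$, is dominated by the Thurston measure $\nu$.

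The second step shows that such a measure is polynomially close to a multiple of $\nu$. Lift two test functions $\psi_1,\psi_2$ from $\mf$ to a small box of quadratic differentials, and distribute the horizontal foliation according to $m_L$. Consider the correlation of the two lifts under the horocycle flow, averaged over a long time. The flow does not change the horizontal foliation, so this average is almost symmetric in $\psi_1$ and $\psi_2$. By the mean ergodic theorem it is also almost a constant times $m_L(\psi_1)\nu(\psi_2)$; an $L^2$ estimate suffices here because $m_L$ is dominated by $\nu$. Hence
\[
m_L(\psi_1) \, \nu(\psi_2) \approx m_L(\psi_2) \, \nu(\psi_1),
\]
and the count follows. All integrals are taken over one relatively compact box. We therefore need no recurrence estimates, no contraction of stable leaves, and no analysis near differentials with multiple zeroes.

Several of these ideas are borrowed. Combining domination by the integer points with ergodicity is Mirzakhani's strategy in \cite{Mir08}; Delecroix, Goujard, Zograf, and Zorich \cite{DGZZ16} use it with the horocycle flow to equidistribute square-tiled surfaces. The closest earlier work is that of Erlandsson and Souto \cite{ES16}, who extended this strategy to non-simple curves by means of a bounded-to-one smoothing map on a generic part of the orbit. Our first step is a version of their construction, defined on the whole orbit and with bounded error. Passing from measures on $\mf$ to horocycle-invariant measures goes back to \cite{LM08,Ham09}. That a spectral gap equidistributes measures of nearly full dimension is a familiar principle; see \cite{Ven10} and, for strata, \cite{San23}. Our contribution is the symmetry argument of \S 4, which makes the approach of \cite{Mir08,ES16} effective.

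\subsection*{Non-filling closed curves.} Whether $\beta$ fills plays no role in the estimate. It matters only in the proof that the leading term is positive, where non-filling curves need one more paragraph. Theorem \ref{theo:main} thus also recovers the count of simple closed geodesics in \cite{EMM22}. To our knowledge it is new for curves that are neither simple nor filling. We do not treat the variants in \cite{AH3} for multi-curves and for Thurston's asymmetric metric.

\subsection*{Organization of the paper.} The quoted results are collected in \S 2. The two steps described above are carried out in \S 3 and \S 4, and \S 5 deduces Theorem \ref{theo:main} from them.

\section{Background material}

\subsection*{Outline of this section.} We list the classical facts we need about currents, foliations, and quadratic differentials, and then state the spectral gap. Throughout the paper $h := 6g-6$.

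\subsection*{Geodesic currents.} See \cite{Bon88,ES22}. Fix a hyperbolic metric on $S_g$. A current is a $\pi_1(S_g)$-invariant Radon measure on the space of unoriented geodesics of $\mathbf{H}^2$. Weighted closed curves are dense in $\cur$ for the weak-$\star$ topology. The pairing $i$ is continuous, symmetric, bilinear, and $\mcg$-invariant. For a closed curve $\gamma$, the number $i(\gamma,\delta)$ is the $\delta$-measure of the geodesics that cross a half-open fundamental segment of an axis of $\gamma$ transversally. Filling closed curves are filling currents and have finite stabilizers in $\mcg$.

Hyperbolic length $\ell$ is the pairing with the Liouville current of the metric. The set $\{\ell = 1\} \subseteq \cur$ is compact, and hence so is the projectivization $\mathcal{PC}_g$. Compactness gives the following bounds for all $\xi,\delta \in \cur$ and all $\alpha$ in a compact set $K$ of filling currents:
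\begin{equation}
\label{eq:compact}
i(\xi,\delta) \preceq \ell(\xi)\,\ell(\delta), \qquad i(\alpha,\delta) \asymp_K \ell(\delta).
\end{equation}
It also shows that the geodesics meeting any ball of radius $R$ in $\mathbf{H}^2$ have $\delta$-measure $O_R(\ell(\delta))$.

\subsection*{Measured foliations and train tracks.} See \cite{FLP12,Hat88,PH92} and \cite[\S 8.9]{Thu80}. We identify $\mf$, with $0$ included, with the space of measured geodesic laminations, that is, of currents $\lambda$ with $i(\lambda,\lambda) = 0$. The integrally weighted simple multi-curves form the subset $\mf(\mathbf{Z})$.

\begin{enumerate}
\item[(F1)] The action of $\mcg$ on the projectivization $\pmf$ is minimal.

\item[(F2)] The non-negative solutions of the switch conditions of a maximal train track embed in $\mf$, and the positive ones form an open subset. In such a chart $\mf(\mathbf{Z})$ is the set of integer solutions and the Thurston measure $\nu$ is Lebesgue measure. The measure $\nu$ is $\mcg$-invariant and satisfies $\nu(tZ) = t^h \nu(Z)$. For $L \geq 1$ there are $O(L^h)$ points of $\mf(\mathbf{Z})$ of length at most $L$.

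\item[(F3)] There are finitely many simple closed curves $\delta_j$ such that $\lambda \mapsto (i(\lambda,\delta_j))_j$ is injective on $\mf$ and piecewise linear in train track charts.

\item[(F4)] For a dense set of $\lambda_0 \in \mf$, the support $\Lambda$ of $\lambda_0$ is minimal and its complementary regions are ideal triangles. Such a $\Lambda$ lies in the interior of a tie neighborhood $N$ of a maximal trivalent train track. This is a union of rectangles, one for each branch, foliated by arcs called ties, whose tangent lines vary continuously and are transverse to $\Lambda$.

\item[(F5)] Train paths lift to uniform quasi-geodesics of $\mathbf{H}^2$. Call a path in $N$ \emph{carried} if it crosses the ties monotonically. Then carried loops are homotopically non-trivial and, by the Morse lemma, there is $R = R(N)$ such that, whenever $p_1,p_2,p_3$ occur in this order on a lift of a carried path, $p_2$ is within distance $R$ of the segment $[p_1,p_3]$.
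\end{enumerate}

\subsection*{Quadratic differentials.} Let $\Q$ be the manifold of marked holomorphic quadratic differentials on $S_g$ with simple zeroes, and let $\Q^1$ be its unit area locus. The group $\mcg$ acts properly discontinuously on $\Q$ and commutes with the action of $\SL$. The holonomies of the edges of a triangulation by saddle connections give local \emph{period coordinates} $(x,y) \in \mathbf{R}^h \times \mathbf{R}^h$. Changes of period coordinates have the form $(x,y) \mapsto (Mx,My)$ with $M$ linear and $|\det M| = 1$, and the area is a bilinear function of $x$ and $y$. The geodesic and horocycle flows are
\[
a_t(x,y) = (e^t x, e^{-t} y), \qquad u_s(x,y) = (x+sy,y),
\]
and $r_\theta$ denotes rotation by $\theta$. The horizontal foliation $\Im(q) \in \mf$, with transverse measure $|dy|$, satisfies $\Im(u_s q) = \Im(q)$ and $\Im(a_t q) = e^{-t} \Im(q)$.

For a closed curve $\delta$, the number $i(\Im(q),\delta)$ is the minimum of $\int |dy|$ over the representatives of $\delta$, and flat geodesics attain it \cite{Str84,DLR10}. The flat length $\ell_q(\delta)$ is comparable to $\ell(\delta)$, uniformly in $\delta$ and in $q$ ranging over a compact set.

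The Masur--Veech measure $\mu$ on $\Q^1$ is $dx\,dy/d\mathrm{Area}$. It is invariant under both actions and has finite mass on $\Q^1/\mcg$ \cite{Mas82,Vee82}. Let $\widehat\mu$ be the corresponding probability measure on the quotient.

\subsection*{The spectral gap.} For $F \in L^2(\widehat\mu)$ put $\mathcal{S}(F) := \|F\|_2 + \sup_{\theta \neq 0} \|F \circ r_\theta - F\|_2/|\theta|$. The next statement is the theorem of Avila and Resende \cite[Theorem 1.1]{AR12}, in the form given by Ratner's decay estimate \cite{Rat87}; see \cite[Appendix B]{AGY06}.

\begin{theorem}
\label{theo:gap}
There is $\eta = \eta(g) \in (0,1)$ such that, for all $F,G \in L^2(\widehat\mu)$ of mean zero and all $t \in \mathbf{R}$,
\[
\left| \int F \cdot (G \circ a_t) \, d\widehat\mu \right| \preceq \mathcal{S}(F) \, \mathcal{S}(G) \, e^{-\eta |t|}.
\]
\end{theorem}

The norm $\mathcal{S}$ is rotation invariant, and $u_s = r_\theta a_t r_{\theta'}$ with $e^t \asymp 1+|s|$. Correlations under $u_s$ therefore decay like $(1+|s|)^{-\eta}$. Expanding the square of the $L^2$ norm gives, for $T \geq 1$,
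\begin{equation}
\label{eq:ergodic}
\left\| \frac{1}{2T} \int_{-T}^T F \circ u_s \, ds - \int F \, d\widehat\mu \right\|_2 \preceq \mathcal{S}(F) \, T^{-\eta/2}.
\end{equation}

\subsection*{Notation.} The expressions $A \preceq B$ and $A = O(B)$ mean $A \leq CB$ and $|A| \leq CB$, and $A \asymp B$ means $A \preceq B \preceq A$. The constant $C$ may depend on $g$, on the curve $\beta$, and on auxiliary choices made once and for all. Subscripts record any further dependence. Exponents depend only on $g$.

\section{Smoothing closed curves}

\subsection*{Outline of this section.} We replace the orbit of a closed curve by integer points of $\mf$; see Proposition \ref{prop:smooth}. We then check that the resulting counting measures are almost invariant.

\subsection*{A distance between currents.} For $\xi,\xi' \in \cur$ and $\phi \in \mcg$ define
\[
d(\xi,\xi') := \sup_{\delta \neq 0} \frac{|i(\xi,\delta) - i(\xi',\delta)|}{\ell(\delta)}, \qquad
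\|\phi\| := \sup_{\delta \neq 0} \frac{\max\{\ell(\phi\delta),\ell(\phi^{-1}\delta)\}}{\ell(\delta)}.
\]
Both are finite by (\ref{eq:compact}). By density, $\delta$ may range over currents or over closed curves. The function $i(\alpha,\cdot)$ is $\ell(\alpha)$-Lipschitz for $d$. Moreover $d$ is homogeneous under scaling, and
\begin{equation}
\label{eq:lip}
d(\phi\xi,\phi\xi') \leq \|\phi\| \, d(\xi,\xi').
\end{equation}
For a function $\psi$ on $\mf$, let $\|\psi\|_\Lip$ be the sum of $\sup|\psi|$ and its Lipschitz constant for $d$.

Until the proof of Theorem \ref{theo:strong}, $\beta$ is a primitive closed curve, $\Orb := \mcg \cdot \beta$, and $k := i(\beta,\beta)$.

\begin{proposition}
\label{prop:smooth}
There is a map $\Orb \to \mf(\mathbf{Z})$, $\gamma \mapsto \widehat\gamma$, whose fibers have cardinality $O(1)$ and which satisfies $d(\gamma,\widehat\gamma) = O(1)$.
\end{proposition}

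\subsection*{Smoothing along a train track.} Fix $\lambda_0$, $\Lambda$, and $N$ as in (F4). We first construct the map near $\lambda_0$.

\begin{lemma}
\label{lem:carried}
The class $[\lambda_0]$ has an open neighborhood $\mathcal{N} \subseteq \mathcal{PC}_g$ such that every geodesic $\gamma \in \Orb$ with $[\gamma] \in \mathcal{N}$ lies in $N$ and is transverse to the ties.
\end{lemma}

\begin{proof}
The tangent lines that are based in the interior of $N$ and transverse to the ties form an open set $\Omega$, which contains the tangent lines of $\Lambda$. If the lemma fails, there are $\gamma_n \in \Orb$ with $\gamma_n/\ell(\gamma_n) \to \lambda_0/\ell(\lambda_0)$ and tangent lines $v_n$ of $\gamma_n$ converging to some $v \notin \Omega$. Since $\Lambda$ has no closed leaf, $\ell(\gamma_n) \to \infty$.

The geodesic through $v$ is not a leaf of $\Lambda$, and it cannot stay in the interior of an ideal triangle. So it crosses a leaf transversally. In $\mathbf{H}^2$ we thus find segments $I_n$ of lifts of $\gamma_n$, of bounded length, and an open neighborhood $\mathcal{G}$ of a lift of that leaf, such that for large $n$ every geodesic in $\mathcal{G}$ crosses $I_n$ transversally. As $\lambda_0(\mathcal{G}) > 0$, for large $n$ we get
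\[
k = i(\gamma_n,\gamma_n) \geq \gamma_n(\mathcal{G}) \geq \frac{\lambda_0(\mathcal{G})}{2\ell(\lambda_0)} \, \ell(\gamma_n) \to \infty,
\]
a contradiction.
\end{proof}

Let $\gamma \in \Orb$ with $[\gamma] \in \mathcal{N}$. Perturb its geodesic representative so that its self-intersections are at most $k$ transverse double points, none of them at a switch. At each crossing, one of the two smoothings is transverse to the ties. Performing these smoothings gives a carried simple multi-curve $\gamma^* \in \mf(\mathbf{Z})$.

\begin{lemma}
\label{lem:close}
We have $d(\gamma,\gamma^*) = O(1)$.
\end{lemma}

\begin{proof}
Let $\delta$ be a current with $\ell(\delta) = 1$. For $p,p' \in \mathbf{H}^2$ let $D(p,p')$ be the $\delta$-measure of the geodesics meeting $[p,p']$. The geodesics meeting a ball of radius $R$ have measure $O(1)$, and a geodesic that meets one side of a triangle meets another. Hence moving $p$ or $p'$ by at most $R$ changes $D(p,p')$ by $O(1)$, and $D$ is additive along geodesics up to $O(1)$. By (F5),
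\begin{equation}
\label{eq:add}
D(p_1,p_3) = D(p_1,p_2) + D(p_2,p_3) + O(1)
\end{equation}
whenever $p_1,p_2,p_3$ occur in this order on a lift of a carried path.

Let $\omega$ be a carried loop, cut into arcs $\omega_1,\dots,\omega_m$ with $m \geq 1$. Write $D(\omega_j)$ for the value of $D$ at the endpoints of a lift of $\omega_j$. Viewing $\omega$ as a deck transformation, we have $i(\omega,\delta) = \lim_n D(p,\omega^n p)/n$ for $p$ on its axis, and therefore for every $p$. Applying (\ref{eq:add}) repeatedly along a lift of $\omega$ gives
\[
i(\omega,\delta) = \sum_{j=1}^m D(\omega_j) + O(m).
\]
If $\gamma$ is simple then $\gamma^* = \gamma$. Otherwise the crossings cut $\gamma$ into at most $2k$ arcs. The components of $\gamma^*$ are homotopic to carried loops made of the same arcs, each arc being used once in total. Hence $i(\gamma,\delta) - i(\gamma^*,\delta) = O(k)$, uniformly in $\delta$.
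\end{proof}

The next lemma is essentially a special case of \cite[Proposition 2.1]{ES16}. We include a short proof.

\begin{lemma}
\label{lem:fibers}
The fibers of $\gamma \mapsto \gamma^*$ have cardinality $O(1)$.
\end{lemma}

\begin{proof}
By (F2), the class of $\gamma^*$ determines its weights, and these determine $\gamma^*$ up to an isotopy along the ties. So we may fix it as a subset $\omega \subseteq N$. It has at most $k+1$ components, since a smoothing adds at most one.

In a rectangle of $N$, call the region between two consecutive strands of $\omega$ a \emph{cell}, and call the tie segments crossing a cell its \emph{rungs}. At a switch, each cell continues into exactly one cell on the other side, with at most one exception: a cell whose two strands enter different branches. The cells therefore line up into chains. A chain either ends at such an exception or closes up into an annulus bounded by components of $\omega$, and each component borders at most two of these annuli. So there are $O(1)$ chains. Choose pairwise disjoint rungs, one in each chain, and let $\Gamma$ be their union with $\omega$. This is a graph with $O(1)$ edges which depends only on $\omega$.

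Undoing the smoothings shows that $\gamma$ is homotopic to a loop that runs once over $\omega$ and, for each crossing, twice over a rung. Slide each of these rungs along its chain to the chosen one. Each endpoint traces a path in $\omega$ that visits any point at most twice, because a point of $\omega$ is an endpoint of at most two rungs. The resulting loop lies in $\Gamma$ and runs over any point at most $8k+1$ times. After cancelling backtracks it is an edge loop of length $O(1)$, and $\Gamma$ has $O(1)$ such loops.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
By (F1), finitely many translates $\phi_j \mathcal{N}$ cover $\pmf$. Along any sequence of distinct $\gamma \in \Orb$, the self-intersection number of $\gamma/\ell(\gamma)$ is $k/\ell(\gamma)^2 \to 0$. So $\Orb$ accumulates projectively only on $\pmf$, and for all but finitely many $\gamma \in \Orb$ we can choose $j$ with $[\gamma] \in \phi_j\mathcal{N}$. Put $\widehat\gamma := \phi_j \big( (\phi_j^{-1}\gamma)^* \big)$ in that case, and $\widehat\gamma := 0$ for the exceptions. Lemmas \ref{lem:close} and \ref{lem:fibers} and (\ref{eq:lip}) finish the proof.
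\end{proof}

\subsection*{The counting measures.} For $L > 0$ define a measure $m_L$ on $\mf$ by
\[
m_L(\psi) := L^{-h} \sum_{\gamma \in \Orb} \psi(\widehat\gamma/L).
\]
Proposition \ref{prop:smooth} and (F2) give
\begin{equation}
\label{eq:upper}
\#\{\gamma \in \Orb \ | \ \ell(\widehat\gamma) \leq L\} \preceq L^h \qquad (L \geq 1).
\end{equation}

\begin{lemma}
\label{lem:invariant}
Let $Z \subseteq \mf$ be compact and let $\phi \in \mcg$. If $\psi$ and $\psi \circ \phi$ are both supported in $Z$, then for $L \geq 1$,
\[
m_L(\psi \circ \phi) = m_L(\psi) + O_Z\left( \|\phi\| \, \|\psi\|_\Lip / L \right).
\]
\end{lemma}

\begin{proof}
Since $\phi$ permutes $\Orb$,
\[
m_L(\psi \circ \phi) - m_L(\psi) = L^{-h} \sum_{\gamma \in \Orb} \left( \psi\big(\phi\widehat\gamma/L\big) - \psi\big(\widehat{\phi\gamma}/L\big) \right).
\]
A term vanishes unless $\widehat\gamma$ or $\widehat{\phi\gamma}$ lies in $LZ$, so $O_Z(L^h)$ terms are non-zero by (\ref{eq:upper}). Both $\phi\widehat\gamma$ and $\widehat{\phi\gamma}$ are within distance $O(\|\phi\|)$ of $\phi\gamma$, so each term is $O(\|\phi\| \, \|\psi\|_\Lip/L)$.
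\end{proof}

\section{The horocycle flow in one box}

\subsection*{Outline of this section.} We choose a box in period coordinates and describe how the horocycle flow returns to it. We then prove the central estimate of the paper, Proposition \ref{prop:symmetry}.

\subsection*{Choosing the box.} Take $q_0 \in \Q^1$ and a triangulation of it by saddle connections. After a rotation, no edge is horizontal. For $q \in \Q$ near $q_0$, write the holonomy of an edge $e$ as $(x_e,y_e)$, with the sign chosen so that $y_e > 0$. In each triangle, the holonomy of the tallest side is the sum of the other two. These are the switch conditions of the maximal train track dual to the triangulation. Thus the period coordinates $x$ and $y$ range in the $h$-dimensional space of real solutions of the switch conditions, and $\Im(q)$ is the foliation with weights $y$. We identify $y$ with this foliation and normalize Lebesgue measure so that $dy = d\nu$.

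For fixed $y$, the unit area condition defines an affine hyperplane with the measure $\mu_y := dx/d\mathrm{Area}$. Solve for one coordinate of $x$ and call the others $z \in \mathbf{R}^{h-1}$. Then $(z,y)$ are coordinates on $\Q^1$ near $q_0$, and
\[
d\mu_y = J(y) \, dz, \qquad d\mu = J(y) \, dz \, dy,
\]
with $J$ smooth and positive. Our box is a product $B = W \times U$ of small open balls in these coordinates, centered at $q_0$, with closure inside the chart. Its slices are $B_y := W \times \{y\}$.

\begin{lemma}
\label{lem:metric}
The box can be chosen so that $d(y,y') \asymp |y-y'|$ for all $y,y' \in U$.
\end{lemma}

\begin{proof}
Move $q_0$ slightly and shrink $U$ so that the map in (F3) is linear on $U$. It is injective, so $|y-y'| \preceq d(y,y')$.

For the other bound, let $q,q' \in \Q$ have period coordinates $(x_0,y)$ and $(x_0,y')$, where $x_0$ is the first coordinate of $q_0$. The map from $q$ to $q'$ that is affine on each triangle has derivative $\mathrm{Id} + O(|y-y'|)$. Applying it to a flat geodesic of $q$ in the class of a closed curve $\delta$ gives
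\[
i(y',\delta) \leq i(y,\delta) + O\left(|y-y'| \, \ell_q(\delta)\right).
\]
Now use $\ell_q(\delta) \preceq \ell(\delta)$ and exchange $y$ and $y'$.
\end{proof}

Fix such a box and a closed ball $U_0 \subseteq U$ of positive radius. A \emph{test function} is a Lipschitz function on $\mf$ supported in $U_0$. Convergence for $d$ implies convergence in $\mf$, so $U_0$ is at positive distance from $\mf \setminus U$. By Lemma \ref{lem:metric}, the norm $\|\psi\|_\Lip$ of a function supported in $U_0$ is therefore comparable to its Euclidean Lipschitz norm.

Fix a smooth, compactly supported function $\chi \geq 0$ on $W$ with integral $1$. For a test function $\psi$ define $f_\psi$ on $B$, extended by zero to $\Q^1$, and $F_\psi$ on $\Q^1/\mcg$ by
\[
f_\psi(z,y) := \frac{\chi(z)\,\psi(y)}{J(y)}, \qquad F_\psi := \sum_{\phi \in \mcg} f_\psi \circ \phi.
\]
Then $\int_{B_y} f_\psi \, d\mu_y = \psi(y)$. By proper discontinuity, each point of $\Q^1$ lies in $O(1)$ translates of $B$. Hence $\mathcal{S}(F_\psi) \preceq \|\psi\|_\Lip$, and $\int_B |G| \, d\mu \preceq \|G\|_2$ for $G \in L^2(\widehat\mu)$. Unfolding gives a constant $b = b(g) > 0$ such that
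\begin{equation}
\label{eq:unfold}
\int F_\psi \, G \, d\widehat\mu = b \int_B f_\psi \, G \, d\mu, \qquad \text{and in particular} \qquad \int F_\psi \, d\widehat\mu = b \, \nu(\psi).
\end{equation}

\subsection*{Returns to the box.} The next two lemmas control the mapping classes that bring the box back to itself.

\begin{lemma}
\label{lem:return}
Let $\phi \in \mcg$.
\begin{enumerate}
\item If $A \in \SL$ and $\phi A B$ meets $B$, then $\|\phi\| \preceq \|A\|$.
\item If $T \geq 1$ and $|s| \leq T$, then on $B \cap (\phi u_s)^{-1} B$ the map $\phi u_s$ has derivative $O(T^2)$. It sends points of $B_y$ to points of $B_{\phi y}$ and carries $\mu_y$ to $\mu_{\phi y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $q$ and $\phi A q$ lie in $B$. For every closed curve $\delta$ we have $\ell(\phi\delta) \asymp \ell_{\phi Aq}(\phi\delta) = \ell_{Aq}(\delta)$. This is within a factor $\|A\|$ of $\ell_q(\delta) \asymp \ell(\delta)$, which proves (1).

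In (2), the map is locally $(x,y) \mapsto (M(x+sy),My)$ with $|\det M| = 1$. It preserves $dx$ and the area, so it preserves the slice measures. Since $\Im(\phi u_s q) = \phi \Im(q)$, the linear map $M$ agrees with $\phi$ on an open subset of $U$, which it sends into $U$. Lemma \ref{lem:metric}, (\ref{eq:lip}), and (1) give $\|M\| \preceq \|\phi\| \preceq T$, and the bound on the derivative follows.
\end{proof}

\begin{lemma}
\label{lem:growth}
For $T \geq 1$ we have $\#\{\phi \in \mcg \ | \ \|\phi\| \leq T\} \asymp T^h$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a primitive filling curve. Its stabilizer is finite and $\ell(\phi\sigma) \leq \|\phi\| \, \ell(\sigma)$. The upper bound thus follows from Proposition \ref{prop:smooth} and (\ref{eq:upper}), applied to $\sigma$.

For the lower bound, fix a non-zero test function $\psi \geq 0$. By Theorem \ref{theo:gap} and (\ref{eq:unfold}), for large $t$,
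\[
\sum_{\phi \in \mcg} \int_B f_\psi(q) \, f_\psi(\phi a_{-t} q) \, d\mu(q) \succeq 1.
\]
The integrand vanishes unless $\Im(q) \in e^{-t}\phi^{-1}U$, a set of Thurston measure $e^{-ht}\nu(U)$. So each term is $O(e^{-ht})$, and $\succeq e^{ht}$ terms are non-zero. The corresponding $\phi$ satisfy $\|\phi\| \preceq e^t$ by Lemma \ref{lem:return}.
\end{proof}

\subsection*{The symmetry argument.} Put $\kappa_0 := \eta/(2h+8)$, with $\eta$ as in Theorem \ref{theo:gap}.

\begin{proposition}
\label{prop:symmetry}
For all test functions $\psi_1,\psi_2$ and all $L \geq 1$,
\[
m_L(\psi_1) \, \nu(\psi_2) = m_L(\psi_2) \, \nu(\psi_1) + O\left( \|\psi_1\|_\Lip \, \|\psi_2\|_\Lip \, L^{-\kappa_0} \right).
\]
\end{proposition}

\begin{proof}
Assume $\|\psi_j\|_\Lip \leq 1$, write $f_j := f_{\psi_j}$ and $F_j := F_{\psi_j}$, and let $T := L^{1/(h+4)}$. For $\phi \in \mcg$ and $y \in U$ define
\[
H^{12}_\phi(y) := \frac{1}{2T} \int_{-T}^T \int_{B_y} f_1(q) \, f_2(\phi u_s q) \, d\mu_y(q) \, ds,
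\]
and extend this function by zero to $\mf$. Define $H^{21}_\phi$ by exchanging the indices. By Lemmas \ref{lem:return} and \ref{lem:growth}, these functions vanish except for $O(T^h)$ mapping classes, all with $\|\phi\| \preceq T$. Since $f_2$ has compact support in $B$, Lemma \ref{lem:return} shows that $f_2 \circ \phi u_s$ is locally $O(T^2)$-Lipschitz on $B$, and hence $O(T^2)$-Lipschitz because $B$ is convex. So $H^{12}_\phi$, and likewise $H^{21}_\phi$, is a test function of norm $O(T^2)$.

\smallskip
\emph{Step 1: symmetry.} The substitution $(q,s) \mapsto (\phi u_s q,-s)$ preserves the slice measures, by Lemma \ref{lem:return}. It gives
\[
H^{12}_\phi = H^{21}_{\phi^{-1}} \circ \phi
\]
on all of $\mf$, both sides being zero at $\lambda$ unless $\lambda$ and $\phi\lambda$ lie in $U$. Lemma \ref{lem:invariant} then gives $m_L(H^{12}_\phi) = m_L(H^{21}_{\phi^{-1}}) + O(T^3/L)$. Summing over $\phi$,
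\begin{equation}
\label{eq:sym}
\sum_\phi m_L\big(H^{12}_\phi\big) = \sum_\phi m_L\big(H^{21}_\phi\big) + O\big(T^{h+3}/L\big).
\end{equation}

\emph{Step 2: evaluation.} The function $E := \sum_\phi H^{12}_\phi - b \, \nu(\psi_2) \, \psi_1$ is a test function of norm $O(T^{h+2})$. By (\ref{eq:unfold}),
\[
E(y) = \int_{B_y} f_1 \cdot \left( \frac{1}{2T} \int_{-T}^T F_2 \circ u_s \, ds - \int F_2 \, d\widehat\mu \right) d\mu_y.
\]
Integrating over $y$ and applying (\ref{eq:ergodic}) gives $\nu(|E|) \preceq T^{-\eta/2}$. The fibers of $\gamma \mapsto \widehat\gamma$ are bounded, and $\mf(\mathbf{Z})$ is a lattice in the coordinate $y$. Comparing a Riemann sum with its integral, we get
\[
m_L(|E|) \preceq L^{-h} \sum_{\lambda \in \mf(\mathbf{Z})} |E(\lambda/L)| \preceq \nu(|E|) + \|E\|_\Lip/L \preceq T^{-\eta/2} + T^{h+2}/L.
\]
Therefore
\[
\sum_\phi m_L\big(H^{12}_\phi\big) = b \, m_L(\psi_1) \, \nu(\psi_2) + O\big(T^{-\eta/2} + T^{h+2}/L\big),
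\]
and the same holds with the indices exchanged. Insert both estimates in (\ref{eq:sym}). Since $T^{h+3}/L = T^{-1}$, the total error is $O(T^{-\eta/2}) = O(L^{-\kappa_0})$.
\end{proof}

\section{Counting closed curves}

\subsection*{Outline of this section.} We spread Proposition \ref{prop:symmetry} over all of $\mf$ using the mapping class group and scaling. We then pass to sharp counts, which gives Theorem \ref{theo:strong}, a more precise form of Theorem \ref{theo:main}.

\subsection*{From local to global estimates.} The measures $m_L$ converge at a polynomial rate.

\begin{theorem}
\label{theo:equid}
There is $n(\beta) \geq 0$ such that, for every compact set $Z \subseteq \mf \setminus \{0\}$, every Lipschitz function $\psi$ supported in $Z$, and every $L \geq 1$,
\begin{equation}
\label{eq:equid}
m_L(\psi) = n(\beta) \, \nu(\psi) + O_Z\left( \|\psi\|_\Lip \, L^{-\kappa_0} \right).
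\end{equation}
\end{theorem}

\begin{proof}
Fix a test function $\psi_0 \geq 0$ supported in the interior of $U_0$ with $\nu(\psi_0) = 1$, and set $n_L := m_L(\psi_0)$. By Proposition \ref{prop:symmetry}, every test function $\psi$ satisfies
\[
m_L(\psi) = n_L \, \nu(\psi) + O\left(\|\psi\|_\Lip \, L^{-\kappa_0}\right).
\]
Choose $t_0 > 1$ so that $\psi_0(\cdot/t)$ is a test function for $1 \leq t \leq t_0$. For such $t$,
\[
n_{tL} = t^{-h} \, m_L\big(\psi_0(\cdot/t)\big) = n_L + O\left(L^{-\kappa_0}\right).
\]
Summing a geometric series shows that $n_L$ has a limit $n(\beta)$ and that $n_L = n(\beta) + O(L^{-\kappa_0})$. This proves (\ref{eq:equid}) for test functions.

Next fix $t > 0$ and $\phi \in \mcg$, and let $\psi$ be supported in $t\phi U_0$. Then $\psi'(\lambda) := \psi(t\phi\lambda)$ is a test function, $\nu(\psi) = t^h \nu(\psi')$, and Lemma \ref{lem:invariant} gives
\[
m_L(\psi) = m_L(\psi \circ \phi) + O_{t,\phi}\left(\|\psi\|_\Lip/L\right) = t^h \, m_{tL}(\psi') + O_{t,\phi}\left(\|\psi\|_\Lip/L\right).
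\]
So (\ref{eq:equid}) holds for $\psi$ when $tL \geq 1$. For bounded $L$ it follows from (\ref{eq:upper}).

Finally, by (F1), the open sets $t\phi\{\psi_0 > 0\}$ cover $\mf \setminus \{0\}$. Hence finitely many functions $\rho_j := \psi_0 \circ (t_j\phi_j)^{-1}$ have a sum $\rho$ that is at least some $\epsilon > 0$ on $Z$. Write $\psi = \sum_j \psi\rho_j/\max\{\rho,\epsilon\}$ and apply the previous paragraph to each term.
\end{proof}

\subsection*{The counting estimate.} For a filling current $\alpha$ let $c(\alpha) := \nu(\{\lambda \in \mf \ | \ i(\alpha,\lambda) \leq 1\}) > 0$.

\begin{theorem}
\label{theo:strong}
Let $\kappa := \kappa_0/2 = \eta/(24g-8)$. For every closed curve $\beta$ there is $n(\beta) > 0$ such that, for every compact set $K$ of filling currents, every $\alpha \in K$, and every $L > 0$,
\begin{equation}
\label{eq:count}
c(\alpha,\beta,L) = n(\beta) \, c(\alpha) \, L^{6g-6} + O_{K,\beta}\left(L^{6g-6-\kappa}\right).
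\end{equation}
If $\beta$ is filling, then $n(\beta) = c(\beta)/(|\Stab(\beta)| \, b_g)$, where $b_g > 0$ depends only on $g$.
\end{theorem}

\begin{proof}
If $\beta$ is the $m$-th power of $\beta_0$, then $c(\alpha,\beta,L) = c(\alpha,\beta_0,L/m)$. So we may assume that $\beta$ is primitive.

\smallskip
\emph{The estimate.} Let $\widehat{c}(L) := \#\{\gamma \in \Orb \ | \ i(\alpha,\widehat\gamma) \leq L\}$. For $L \geq 1$ put $\epsilon := L^{-\kappa}/10$. Choose $\epsilon^{-1}$-Lipschitz functions $\theta_\pm \colon \mathbf{R} \to [0,1]$ with $\theta_- \leq \mathbf{1}_{(1/2,1]} \leq \theta_+$ which differ only within distance $\epsilon$ of $1/2$ and $1$. Set $\psi_\pm := \theta_\pm(i(\alpha,\cdot))$. By (\ref{eq:compact}), these functions are supported in a compact subset of $\mf \setminus \{0\}$ depending only on $K$, and $\|\psi_\pm\|_\Lip \preceq_K \epsilon^{-1}$. Homogeneity of $\nu$ gives $\nu(\psi_\pm) = (1-2^{-h})\,c(\alpha) + O_K(\epsilon)$. The difference $\widehat{c}(L) - \widehat{c}(L/2)$ lies between $L^h m_L(\psi_-)$ and $L^h m_L(\psi_+)$, so Theorem \ref{theo:equid} yields
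\[
\widehat{c}(L) - \widehat{c}(L/2) = n(\beta) \, c(\alpha) \, (1-2^{-h}) \, L^h + O_K\left(L^{h-\kappa}\right).
\]
Sum this over the scales $L/2^j \geq 1$. Since $\widehat{c}(1) = O_K(1)$ by (\ref{eq:upper}), we obtain
\[
\widehat{c}(L) = n(\beta) \, c(\alpha) \, L^h + O_K\left(L^{h-\kappa}\right).
\]
By Proposition \ref{prop:smooth}, $\widehat{c}(L-C) \leq c(\alpha,\beta,L) \leq \widehat{c}(L+C)$ for some $C = C(K,\beta)$. This proves (\ref{eq:count}) for large $L$. The count is bounded for bounded $L$ and vanishes for small $L$, so (\ref{eq:count}) holds for all $L > 0$.

\smallskip
\emph{The leading term for filling curves.} Suppose $\beta$ is filling. Then $\Stab(\beta)$ is finite and $i(\alpha,\phi\beta) \preceq_K \|\phi\|$. Lemma \ref{lem:growth} gives $c(\alpha,\beta,L) \succeq_K L^h$ for large $L$, so $n(\beta) > 0$.

Fix a primitive filling curve $\sigma$. Since $i(\sigma,\phi\beta) = i(\beta,\phi^{-1}\sigma)$, counting mapping classes gives $|\Stab(\beta)| \, c(\sigma,\beta,L) = |\Stab(\sigma)| \, c(\beta,\sigma,L)$. Comparing leading terms proves the formula for $n(\beta)$, with $b_g := c(\sigma)/(|\Stab(\sigma)| \, n(\sigma))$. This completes the proof for filling curves.

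\smallskip
\emph{Positivity for the remaining curves.} We adapt an argument of Erlandsson and Souto \cite{ES19}. Take $\lambda_0$ as in (F4) in the interior of $U_0$. The support of a non-zero current $\delta$ with $i(\lambda_0,\delta) = 0$ consists of leaves of $\Lambda$, and so projects onto $\Lambda$ by minimality. Since $\beta$ crosses $\Lambda$, such a current has $i(\beta,\delta) > 0$. Thus $\beta + \lambda_0$ is filling, and there is $\epsilon > 0$ with $i(\beta+\lambda_0,\delta) \geq 2\epsilon \, \ell(\delta)$ for all $\delta$. Let
\[
\Phi_L := \{\phi \in \mcg \ | \ d(\phi\sigma/L,\lambda_0) \leq \epsilon\}.
\]
Apply Theorem \ref{theo:equid} to $\sigma$ and to a non-zero test function $\psi \geq 0$ supported within distance $\epsilon/2$ of $\lambda_0$. As $n(\sigma) > 0$, this gives $\#\Phi_L \succeq L^h$ for large $L$.

For $\phi \in \Phi_L$, the current $\xi_\phi := \beta + \phi\sigma/L$ satisfies $i(\xi_\phi,\delta) \asymp \ell(\delta)$ for all $\delta$. If $\phi,\phi' \in \Phi_L$ and $\phi^{-1}\beta = \phi'^{-1}\beta$, then $\phi'\phi^{-1}$ sends $\xi_\phi$ to $\xi_{\phi'}$, and so $\|\phi'\phi^{-1}\| = O(1)$. By Lemma \ref{lem:growth}, the map $\phi \mapsto \phi^{-1}\beta$ has fibers of cardinality $O(1)$ on $\Phi_L$. Its values satisfy $i(\sigma,\phi^{-1}\beta) = i(\phi\sigma,\beta) \preceq L$. Hence $c(\sigma,\beta,L) \succeq L^h$ for large $L$, and $n(\beta) > 0$.
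\end{proof}

Theorem \ref{theo:main} follows, with $n(\alpha,\beta) = n(\beta)\,c(\alpha)$. We have not computed $b_g$. Its value is determined by the asymptotic count, and expressions for it as a volume can be found in \cite{RS19,AH3}.

\end{document}
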